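# Polar Nematic Order in the Mott Insulator of Spin-1 Bosons on the Square Lattice at Unit Filling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of the $S=1$ Bose-Hubbard model on the square lattice at unit filling is a Mott insulator with nematic long-range order, provided that $t/U_0$ and $U_2/U_0$ are positive and sufficiently small. The bounds are uniform in the system size, and the occupation numbers are not truncated. The order is polar and nearly saturated: in the thermodynamic limit, an arbitrarily weak quadratic Zeeman field puts almost all atoms into the $S^z=0$ state. The proof is an induction on length scales that uses the absence of a sign problem for every spin quantization axis. It requires neither reflection positivity nor an effective spin Hamiltonian.

**Keywords:** $S=1$ Bose-Hubbard model, Mott insulator, nematic order, polar phase, continuous symmetry breaking, rigorous results

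---

Cold bosons in a deep optical lattice form a Mott insulator (MI) [1]. If their hyperfine spin is not frozen, virtual doublon-holon pairs couple the spins on neighboring sites, and the insulator can order without carrying a magnetic moment [2,3]. The standard description of this situation is the $S=1$ Bose-Hubbard model (BHM),

$$
\mathcal H=-t\sum_eT_e+\sum_xv_x,\qquad v_x=\frac{U_0}2(n_x-1)^2+\frac{U_2}2(\mathbf S_x^2-2n_x).\tag{1}
$$

Here $T_e=\sum_\alpha(a^\dagger_{x\alpha}a_{y\alpha}+\mathrm{h.c.})$ for a bond $e=\langle x,y\rangle$, and $\alpha=0,\pm1$. We use a periodic lattice of $N_s=L\times L$ sites with even $L\ge4$. A chemical potential $U_0/2$ is included in $v_x$.

Mean-field theory predicts a nematic MI for $U_2>0$ [3]. Toga *et al.* [4] obtained such a state at unit filling by variational Monte Carlo calculations, and described its spin structure as rod-like. Nematic order was later supported by quantum Monte Carlo simulations [5] and exact diagonalization [6].

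Rigorous information is more limited. Katsura and Tasaki [7] proved that the ground state is a saturated ferromagnet for $U_2<0$, and that it is *unique and a spin singlet for $U_2>0$ and an even particle number*. The latter theorem, which we shall use, leaves open whether there is any order. Tasaki [8] proved polar order for a sufficiently large quadratic Zeeman term, or in the low-density limit. For the bilinear-biquadratic spin model that arises as $t/U_0\to0$, nematic order was found numerically in two dimensions [9] and proved in part of the phase diagram in three or more dimensions [10,11]. Those proofs need reflection positivity, which is unavailable for eq. (1). Recent proofs of Néel order [12,13] and of three-dimensional Bose condensation [14] concern other systems. To our knowledge, nematic order has not been proved on the square lattice for either model.

In this letter, we prove it for the BHM itself. Let $E(N)$ be the lowest energy with $N$ atoms, let $N_0$ be the number of atoms with $\alpha=0$, and define the nematic operator of ref. 4,

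$$
\hat Q_z=\frac1{N_s}\sum_x\Big[(S_x^z)^2-\frac13\mathbf S_x^2\Big].
$$

**Theorem.** *For every $\eta>0$ there is $c>0$ such that the following hold whenever $0<t/U_0\le c$ and $0<U_2/U_0\le c$.*

*(A) For all $L$ and all $N\ne N_s$, $E(N)\ge E(N_s)+c_0U_0$, where $c_0>0$ is an absolute constant. The momentum distribution of the unit-filling ground state $\Psi$ is bounded uniformly in $L$.*

*(B) For all $L$,*

$$
\langle\Psi|\hat Q_z^2|\Psi\rangle\ge\frac4{45}-\eta.\tag{2}
$$

*(C) For every $q>0$, the unit-filling ground states of $\mathcal H-qN_0$ satisfy $\liminf_{L\to\infty}\langle N_0\rangle/N_s\ge1-\eta$.*

The number $4/45$ is the value for a perfectly ordered polar state, averaged over the direction of its axis.

Our method is to bound the energy cost of local disorder in arbitrary states. Put $J=t^2/U_0$, $E_0=\inf_NE(N)$, and $\mathcal E(\Phi)=\langle\Phi|\mathcal H-E_0|\Phi\rangle/J$. For real quantities $X_x(\Phi)$ labeled by sites or bonds, we write

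$$
X_x\preceq(\theta,M)\quad\text{if}\quad\sum_x\big(X_x(\Phi)-\theta\big)_+\le M\mathcal E(\Phi)\ \text{ for all unit vectors }\Phi.\tag{3}
$$

An operator stands for its expectation value. In that case eq. (3) says that $\sum_{x\in\Omega}X_x\le\theta|\Omega|+M(\mathcal H-E_0)/J$ for every set $\Omega$, so it also applies to mixed states. Such bounds can be translated, added, and averaged. If each label conflicts with at most $n$ others, it suffices to treat conflict-free sets, at the price of a factor $n+1$ in $M$. Below, $C$ denotes absolute constants, distances use the maximum norm, and $3\times3$ matrices carry the Hilbert-Schmidt norm.

Let $p_x$ project onto $n_x=1$, and let $W_{xy}$ exchange the contents of two sites. We measure disorder by $D_{xy}=1-p_xp_yW_{xy}$, with $D_{xx}=0$. Writing one transposition as a product of three gives

$$
D_{xy}\le C(D_{xy'}+D_{y'y}).\tag{4}
$$

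Our main estimate is that, for any fixed small $\delta$, sufficiently small $c$, and all large $r$,

$$
D_{x,x+u}\preceq(\delta,r^{3.5})\qquad(|u|\le r).\tag{5}
$$

The exponent needs only to be less than 4, because measuring the spin of an $\ell\times\ell$ block will cost an energy of order $\ell^{-4}$ per site.

We use three consequences of positivity. After the sign change $a_{x,-1}\to-a_{x,-1}$, we have $\mathbf S_x^2=n_x(n_x+1)-\Theta_x^\dagger\Theta_x$ with $\Theta_x=a_{x0}^2+2a_{x1}a_{x,-1}$. Thus all off-diagonal elements of $\mathcal H$ between occupation configurations $\sigma$ are nonpositive. By rotation invariance, this holds for every quantization axis.

First, write $\Phi=e^{i\varphi}|\Phi|$. Summing over unordered pairs,

$$
J\mathcal E(\Phi)=J\mathcal E(|\Phi|)+\sum_{\{\sigma,\sigma'\}}|\mathcal H_{\sigma\sigma'}\Phi(\sigma)\Phi(\sigma')|\,|e^{i\varphi(\sigma)}-e^{i\varphi(\sigma')}|^2.\tag{6}
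$$

Hence $\Phi_n=e^{in\varphi}|\Phi|$ satisfies $\mathcal E(\Phi_n)\le n^2\mathcal E(\Phi)$ for $n\ge1$.

Second, choose $C/\epsilon$-Lipschitz functions $F_i\ge0$ on the circle, supported on arcs of length $\epsilon/2$, with $\sum_iF_i^2=1$ and at most two nonzero at any point. Then

$$
\sum_i\mathcal E\big(F_i(\varphi)|\Phi|\big)\le C\epsilon^{-2}\mathcal E(\Phi).\tag{7}
$$

To see this, divide $\Phi$ by the positive ground state on each connected component of configuration space. The energy becomes a sum of squared differences with positive weights, plus a nonnegative multiple of the squared norm. The map $z\mapsto(|z|F_i(\arg z))_i$ preserves norms and is $C/\epsilon$-Lipschitz, which proves eq. (7).

Third, put $\omega=|\Phi|^2$. Each local off-diagonal term in the energy of $\sqrt\omega$ is a negative multiple of an overlap $\sum_{\bar\sigma}\sqrt{\omega(\beta,\bar\sigma)\omega(\beta',\bar\sigma)}$. Here $\beta,\beta'$ are local configurations and $\bar\sigma$ describes all other sites. By the Schwarz inequality, a Markov map acting on $\bar\sigma$ cannot decrease this overlap. This standard data-processing property lets us apply random moves independently in separated regions and estimate their energy costs one region at a time.

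We begin with the charge sector. Let $d_x=(n_x-1)^2$ and $d(\Omega)=\sum_{x\in\Omega}d_x$. For $c\le1/8$, we have $U_0d_x/4\le v_x\le CU_0d_x$. If $P(n,n')$ is the distribution of the occupation numbers on $e$, put

$$
K_e=t\sum_{n,n',\pm}(n+n')\sqrt{P(n,n')P(n\mp1,n'\pm1)}.
$$

We say that an operator has *size* $\lambda$ on $e$ if it connects $(n,n')$ only to $(n\mp1,n'\pm1)$, with norm at most $\lambda(n+n')$. Its expectation is then at most $\lambda K_e/t$ in modulus. In particular, $T_e$ has size 1. Separating the terms that contain $P(1,1)$ gives

$$
K_e\le Ct\big(\langle d(e)\rangle^{1/2}+\langle d(e)\rangle\big)\le CJ/\kappa+\kappa U_0\langle d(e)\rangle\tag{8}
$$

for any fixed $\kappa>0$, once $c$ is small.

The terms of $\mathcal H$ that do not touch $\Omega$ sum to at least $E_0$, since we may put exactly one atom on every site of $\Omega$. With $\Omega_k$ the $k$-neighborhood of $\Omega$, eq. (8) therefore gives

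$$
U_0\langle d(\Omega)\rangle\le4J\mathcal E+CJ|\Omega|+\tfrac12U_0\langle d(\Omega_1)\rangle.
$$

Iterating, with $|\Omega_k|\le(2k+1)^2|\Omega|$, we obtain

$$
U_0d_x/J\preceq(C,C),\qquad K_e/J\preceq(C,C).\tag{9}
$$

Part (A) now follows from a world-line argument in the spirit of ref. 15; see ref. 16 for a Mott gap of fermions with gapless spins. Expand $\langle\sigma|e^{-n\tau_0\mathcal H}|\sigma\rangle$ in paths, all of which have nonnegative weight. Divide space-time into cells of one site and duration $\tau_0$, and mark a cell if $n_x\neq1$ at some time in it. Both ends of a hop are marked. Therefore the charge $\sum(n_x-1)$ carried by a connected cluster of marked cells is constant in time. For $N\ne N_s$, there must be a self-avoiding chain of $n$ marked cells starting in the first time slab. There are at most $N_s6^n$ such chains.

Fix a small absolute $\kappa_0$ and set $\kappa_0U_0\tau_0=\ln24$. A marked cell either contains a hop or has $d_x\ge1$ throughout. Its indicator is thus at most

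$$
24^{-1}\,e^{\kappa_0U_0\int d_x\,d\tau}\,24^{\#\{\text{hops touching }x\}}.
$$

For a set $\Omega$ of cells in one slab, the last two factors are bounded by replacing $\mathcal H$ with

$$
\mathcal H-\kappa_0U_0d(\Omega)-(24^2-1)t\sum_{e\text{ touching }\Omega}T_e\ \ge\ E_0-CJ|\Omega|,
$$

where we used eqs. (8) and (9). For small $c$, we have $e^{CJ\tau_0}\le2$, so each prescribed cell costs a factor $1/12$. Hence $\langle\sigma|e^{-n\tau_0\mathcal H}|\sigma\rangle\le N_s2^{-n}e^{-n\tau_0E_0}$. Summing over $\sigma$ and letting $n\to\infty$ gives $E(N)\ge E_0+(\ln2)/\tau_0$ for $N\neq N_s$, and thus $E_0=E(N_s)$. Finally,

$$
c_0U_0\,n(\mathbf k)\le\sum_\alpha\big\langle[a^\dagger_{\mathbf k\alpha},[\mathcal H,a_{\mathbf k\alpha}]]\big\rangle\le CU_0 .
$$

This proves (A). From now on, all states have $N=N_s$.

Next, we examine the spins at short distances. We claim that, for any fixed $r_*$ and sufficiently small $c$,

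$$
D_{x,x+u}\preceq(Cr^{-0.1},Cr^{3.1})\qquad(|u|\le r,\ 1\le r\le r_*).\tag{10}
$$

Given the configuration $\bar\sigma$ outside a bond $e$, let $\mathbf a$ and $\mathbf b$ be the amplitudes of $\Phi$ with occupations $(1,1)$ and $(0,2)$ on $e$. We regard both as two-spin tensors, so that $\mathbf b$ is symmetric. Their hopping energy is $-2\sqrt2\,t\,\mathrm{Re}\langle\mathbf a,\mathbf b\rangle$. Take $t/U_0\le\tau\le1$ and $\lambda=(\tau t/U_0)^2$. Call $\bar\sigma$ *weak* if $\|\mathbf b\|<\sqrt\lambda\|\mathbf a\|/2$. Let $\mathcal B_e$ be the set of configurations that have a weak $\bar\sigma$, or occupations other than $(1,1)$ on $e$.

On each of a set of separated bonds, change $(1,1)$ into $(0,2)$ with probability $\lambda$ by moving the atom. The diagonal energy rises by at most $C\tau^2J$ per bond, and the overlaps touching that bond lose at most a fraction $\lambda$. For weak $\bar\sigma$, the hopping overlap rises from at most $\sqrt{\lambda/2}\,\|\mathbf a\|^2$ to at least $\sqrt{\lambda(1-\lambda)}\,\|\mathbf a\|^2$. This gains an energy of at least $\tau J\|\mathbf a\|^2/C$. The new state has energy at least $E_0$, so eq. (9) yields

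$$
\omega(\mathcal B_e)\preceq(C\tau,C/\tau).\tag{11}
$$

A second random move detects spin gradients. Given a set $\Omega$ of bonds, put $R_0=(U_0/U_2)^{1/4}$ and use the logarithmic cutoff

$$
\vartheta_x=\frac\pi2\Big(1-\frac{\ln(1+\operatorname{dist}(x,\Omega))}{\ln R_0}\Big)_+,\qquad\sum_{\langle x,y\rangle}(\vartheta_x-\vartheta_y)^2\le\frac{C|\Omega|}{\ln R_0}.
$$

In first quantization, independently replace the spin of each atom at $x$ by a uniformly random one with probability $\sin^2\vartheta_x$. Positions are unchanged. For a hop from $x$ to $y$, we may match the events "spin kept" and "spin replaced" on the two sides. The overlap is therefore at least its old value times

$$
\cos\vartheta_x\cos\vartheta_y+\sin\vartheta_x\sin\vartheta_y\ge1-\tfrac12(\vartheta_x-\vartheta_y)^2.
$$

The interaction can rise only where $\vartheta_x\ne0$, and there by at most $CU_2\langle d_x\rangle$. On $e\in\Omega$, both spins are erased, which gains at least

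$$
g_e=2\sqrt2\,t\sum_{\bar\sigma}\big(\|\mathbf a\|\|\mathbf b\|-\mathrm{Re}\langle\mathbf a,\mathbf b\rangle\big).
$$

By eq. (9), $g_e/J\preceq(C/\ln R_0,C)$. Since $\mathbf b$ is symmetric, each summand is at least $\|\mathbf b\|\,\|\mathbf a-W_e\mathbf a\|^2/(8\|\mathbf a\|)$. Consequently,

$$
G_e:=\sum_{\sigma\notin\mathcal B_e}|\Phi(\sigma)-\Phi(W_e\sigma)|^2\preceq\Big(\frac C{\tau\ln R_0},\frac C\tau\Big).\tag{12}
$$

Now write $W_{x,x+u}$ as a product of at most $4r$ bond exchanges, and follow a configuration through them. If it never meets the corresponding set $\mathcal B_e$, apply the Schwarz inequality to the successive differences. Otherwise, compare the initial amplitude with the first bad configuration and the final amplitude with the last one. Exchanges are bijections, so

$$
\langle D_{x,x+u}\rangle\le C\sum_{e\text{ in the product}}\big[\omega(\mathcal B_e)+rG_e\big].
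$$

Choosing $\tau=r^{-1.1}$ and $c$ small proves eq. (10).

We need one more local estimate. Let $B_h(x)$ be the $h\times h$ block with corner $x$. Suppose that $b=B_h(x)$ and $b'=B_h(x+u)$ are disjoint, with $h\ge4$. A *sector* is specified by the configuration outside $b\cup b'$ and by the number of atoms of each spin in each block. We claim that the phase is nearly constant on sectors:

$$
\Delta_x(\Phi):=\min_{\tilde\varphi}\sum_\sigma\omega(\sigma)|e^{i\varphi(\sigma)}-e^{i\tilde\varphi(\sigma)}|^2\preceq\big(C/h,\ e^{h^C}\big),\tag{13}
$$

where $\tilde\varphi$ runs over functions constant on every sector.

To make this uniform in $t/U_0$, we define *core* configurations, and a distribution $\nu$ on each sector containing them, in two cases.

- If $t/U_0\ge h^{-2}$, a core configuration has at most $h^3$ atoms in $b\cup b'$, and $\nu$ is uniform on the sector.
- If $t/U_0<h^{-2}$, a core configuration has one atom per site in $b\cup b'$. The distribution $\nu$ gives relative weight 1 to these configurations, and $(t/U_0)^2$ to those reached from them by one hop inside a block.

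In both cases, eq. (9) shows that the probability outside the core is $\preceq(C/h,C)$. The support of $\nu$ is connected, with diameter at most $k_0=h^C$, by hops satisfying $t\sqrt{\nu(\sigma)\nu(\sigma')}\ge J/G$, where $G=e^{h^C}$. The $\nu$-average of $U_0d(b\cup b')$ is at most $h^CJ$.

For a separated set $I$ of block pairs, redraw each core configuration from $\nu$ with probability $\lambda\le1/2$. Let $\bar\omega$ be the core mass of a sector, and put $\tilde\omega=\omega+\lambda\bar\omega\nu$. The move on one pair produces a distribution between $(1-\lambda)\tilde\omega$ and $\tilde\omega$. By eq. (9) and the variational principle, the total hopping gain from replacing $\omega$ with $\tilde\omega$ is therefore at most $CJ\mathcal E+\lambda h^CJ|I|$.

Put $f=\tilde\omega/(\bar\omega\nu)$. On one of the above hops, the gain is at least

$$
t\sqrt{\tilde\omega(\sigma)}\Big(\sqrt{\tilde\omega(\sigma')}-\sqrt{\omega(\sigma')}\Big)\ge\frac{J\lambda\bar\omega}{2G}\sqrt{\frac{f(\sigma)}{f(\sigma')}}.
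$$

Thus the core mass of the sectors in which some neighboring ratio of $f$ exceeds $Z^2$ is $\preceq(Gh^C/Z,\ Gh^C/(\lambda Z))$. Choose $Z=Gh^{C+1}$ and $\lambda=Z^{-2k_0}/2$. In every other sector, $\max f\ge1$ implies $f\ge2\lambda$, and hence $\omega\ge\lambda\bar\omega\nu$. There, $\bar\omega$ times the squared oscillation of $e^{i\varphi}$ on the core is at most $k_0G/(\lambda J)$ times the contribution of these hops to eq. (6). Summing proves eq. (13).

We now pass to the magnetic structure at long distances. Let $\rho_x$ be the matrix of operators $\rho_x^{\alpha\beta}=p_xa^\dagger_{x\beta}a_{x\alpha}$, and let $\rho_B$ be its average over a block $B$. For $x\ne y$, we have $D_{xy}=1-\operatorname{tr}\rho_x\rho_y$. A *block observable* on $B=B_\ell(x)$ and $B'=B_\ell(x+u)$ is a fixed finite sum of products of smooth functions of Hermitian linear combinations of the entries of $\rho_B$ and $\rho_{B'}$. It commutes with every $n_y$ and $v_y$. For two block observables,

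$$
[X,[X',T_e]]\ \text{ has size }\ C\ell^{-4}.\tag{14}
$$

Indeed, Fourier transformation reduces this to products $\mathcal U,\mathcal U'$ of single-site unitaries that differ from 1 by $O(|\lambda|\ell^{-2})$ and $O(|\lambda'|\ell^{-2})$. Then $[\mathcal U',T_e]=T'\mathcal U'$, where $T'$ acts on $e$ and has size $C|\lambda'|\ell^{-2}$. Commuting $\mathcal U$ with $T'$ supplies another factor $\ell^{-2}$, and so does $\|[\mathcal U,\mathcal U']\|\le C|\lambda\lambda'|\ell^{-2}$.

To compare different scales, we attach commuting variables to the blocks by the usual tomographic measurement. On each singly occupied site, use the measurement $3|w\rangle\langle w|\,dw$, with $dw$ uniform on unit vectors, and record $\xi_x=4|w\rangle\langle w|-1$. Record $\xi_x=0$ on the other sites. The mean of $\xi_x$ is $\rho_x$.

Let $V$ be the isometry that realizes this measurement. In eq. (3), a function $F(\xi)$ stands for $V^\dagger F(\xi)V$. Cross terms between distinct sites vanish, so $\|\xi_BV-V\rho_B\|\le C/\ell$ for each component. By Fourier transformation and telescoping, a block observable $X$ and the same expression $F$ in $\xi_B,\xi_{B'}$ (its *symbol*) satisfy

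$$
\|FV-VX\|\le C/\ell.\tag{15}
$$

For a product of $k$ fixed factors, the bound is $C^k/\ell$.

The next estimate turns a bound on means into a bound on fluctuations. Let $X_x$ be a Hermitian block observable. Suppose that, whenever the sets $B\cup B'$ for $x\in I$ are mutually disjoint,

$$
\ell^2\sum_{x\in I}\big(\langle X_x\rangle-\theta\big)\le M\mathcal E,\qquad\text{with }1/\ell\le\theta\le1.\tag{16}
$$

For example, suppose that $\langle X_x\rangle$ is bounded by the average of $Y_{yy'}$ over $y\in B$ and $y'\in B'$, and that $Y_{y,y+v}\preceq(\theta,M/4)$ for each displacement $v$ that occurs. Then eq. (16) holds, because there are fewer than $4\ell^2$ displacements. We claim that eq. (16) implies

$$
(F_x-4\theta)_+\preceq\Big(\frac{CM}{\theta^2\ell^4}+\frac C{\theta\ell},\ CM\Big).\tag{17}
$$

The proof is a version of IMS localization. Measure the commuting operators $X_x$, $x\in I$, with Kraus operators $\psi(X_x-s_x)$, where $\psi$ is a normalized even bump function scaled to $(-\theta,\theta)$. Averaging over outcomes amounts to conjugating by $\exp(i\sum_x\lambda_xX_x)$, with independent centered $\lambda_x$ of variance $C/\theta^2$. A bond meets at most two supports. By eqs. (9) and (14), the mean excess energy afterwards is at most

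$$
\mathcal E+C\theta^{-2}\ell^{-4}(\ell^2|I|+\mathcal E).
$$

For each outcome, apply eq. (16) to the set $\{x:s_x>2\theta\}$. A label is always selected if $X_x>3\theta$, and never if $X_x<\theta$. On average, the left side is therefore at least $\ell^2\sum_{x\in I}\langle(X_x-3\theta)_+\rangle$. Since $C\ell^2$ such sets $I$ cover the lattice,

$$
(X_x-3\theta)_+\preceq(CM\theta^{-2}\ell^{-4},CM).
$$

Finally, take a smooth function between $(y-4\theta)_+$ and $(y-3\theta)_+$. By Fourier transformation, eq. (15) transfers it from $X_x$ to $F_x$ with error at most $C/(\theta\ell)$. This proves eq. (17).

Let $\pi(\xi)$ be a rank-one projector closest to $\xi$. We define the *misalignment* of two matrices by

$$
m(\xi,\xi')=\|\pi(\xi)-\pi(\xi')\|+\big(\|\xi-\pi(\xi)\|-C_0\delta\big)_++\big(\|\xi'-\pi(\xi')\|-C_0\delta\big)_+,
$$

where $C_0$ is a large absolute constant and $\delta$ is small. The function $m$ is bounded and obeys the triangle inequality. It also satisfies

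$$
\|\xi-\xi'\|\le m(\xi,\xi')+2C_0\delta,\qquad m(\xi,\operatorname{avg}_i\xi_i)\le C\operatorname{avg}_im(\xi,\xi_i).\tag{18}
$$

For the second bound, consider the convex set of Hermitian matrices that commute with $\pi(\xi)$ and lie within $C_0\delta$ of it. Each $\xi_i$ is within $Cm(\xi,\xi_i)$ of this set. All matrices in the set have $\pi(\xi)$ as their top eigenprojector, with a gap of order one. Convexity and eigenvector perturbation theory give the claim.

Misalignment is controlled by a commutator. The eigenprojectors of $\mathbf n\cdot\mathbf S$, for a dense set of axes $\mathbf n$, span the Hermitian $3\times3$ matrices. A given rank-one projector $\Pi$ has three nonzero diagonal elements for a dense set of axes. By compactness, there are finitely many axes and an absolute $s>0$ such that, for every $\Pi$, the axes with $\min_\alpha\Pi^{\alpha\alpha}\ge9s$ still provide a spanning set.

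Take a smooth function $0\le\gamma\le1$ that vanishes below 1 and equals 1 above 2. For each axis, put $\chi(\xi)=\prod_\alpha\gamma(\xi^{\alpha\alpha}/4s)$. Then

$$
m\le C\Big[(1-\operatorname{tr}\xi\xi'-8\delta)_++\sum_{w}\sum_{\zeta=\xi,\xi'}\big(-\langle w|\zeta|w\rangle-\delta\big)_++\sum_{\text{axes},\,\alpha}\chi(\xi)^2\big|[\xi,\xi']^{\alpha\alpha}\big|\Big],\tag{19}
$$

where $w$ runs over a finite $\delta$-net of unit vectors.

To verify eq. (19), let $\varsigma$ be the sum of the first two groups of terms. Both matrices have trace in $[0,1]$ and eigenvalues at least $-C(\delta+\varsigma)$, while $\operatorname{tr}\xi\xi'\ge1-8\delta-\varsigma$. Each is therefore within $C(\delta+\varsigma)$ of a rank-one projector. This fixes $C_0$ and bounds the last two terms of $m$. We may assume that $\varsigma$ is small, so that both matrices are close to $\Pi=\pi(\xi)$. The gap of $\xi$ then gives

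$$
\|\pi(\xi')-\Pi\|\le C\|(1-\Pi)\xi'\Pi\|\le C\|[\xi,\xi']\|,
$$

and the spanning property completes the proof.

Write $m^\ell_u=m(\xi_{B_\ell(x)},\xi_{B_\ell(x+u)})$. The last terms in eq. (19) come from the symbols of

$$
O_x=\pm i\,\chi(\rho_B)\,(\rho_B\rho_{B'}-\rho_{B'}\rho_B)^{\alpha\alpha}\,\chi(\rho_B).
$$

The first term corresponds to the block average of $D$, up to $O(\ell^{-2})$. The middle terms correspond to nonpositive operators. Now assume that $D_{x,x+v}\preceq(\delta,M)$ for $|v|\le|u|+\ell$, and that every $O_x$ satisfies eq. (16) with $\theta\le C\delta$. For large $\ell$, eqs. (17) and (19) give

$$
(m^\ell_u-C\theta)_+\preceq\Big(C_\delta\Big[\frac M{\theta^2\ell^4}+\frac1{\theta\ell}\Big],\ CM\Big),\tag{20}
$$

where only $C_\delta$ depends on $\delta$.

We shall bound $O_x$ in two ways, using the occupation basis of its own axis. Its matrix elements are imaginary and connect $\sigma$ only to $\sigma'=W_{yy'}\sigma$, with $y\in B$ and $y'\in B'$. Hence $\langle O_x\rangle$ is at most the average over $y,y'$ of

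$$
\sum_{\sigma:\,n_y=n_{y'}=1}\chi(\sigma)\chi(\sigma')\,|\Phi(\sigma)\Phi(\sigma')|\,\big|\sin\big(\varphi(\sigma)-\varphi(\sigma')\big)\big|.\tag{21}
$$

The first bound amplifies the phase. For $|y|\le\pi$, we have $\sum_{n\ge1}n^{-2}(1-\cos ny)=\pi|y|/2-y^2/4\ge\pi|y|/4$. Moreover,

$$
\sum_{\sigma:\,n_y=n_{y'}=1}|\Phi(\sigma)\Phi(\sigma')|\big[1-\cos n(\varphi(\sigma)-\varphi(\sigma'))\big]=\langle D_{yy'}\rangle_{\Phi_n}-\langle D_{yy'}\rangle_{|\Phi|}.
$$

Thus expression (21) is at most $C\theta+C\sum_{n\le1/\theta}n^{-2}\langle D_{yy'}\rangle_{\Phi_n}$. Since $\mathcal E(\Phi_n)\le n^2\mathcal E(\Phi)$,

$$
D_{x,x+v}\preceq(\theta,M)\ \text{ for }|v|\le|u|+\ell\quad\Longrightarrow\quad O_x\text{ satisfies eq. (16) with }(C\theta,CM/\theta).\tag{22}
$$

This bound leaves an error of order $\delta$ at every scale, and such errors cannot be summed. The second bound removes the difficulty. Let $h\le\sqrt\ell$ be large, depending on $\delta$, and suppose that

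$$
(m^h_v-C\delta)_+\preceq(Ch^{-1/5},M)\qquad(|v|\le|u|+\ell).\tag{23}
$$

We claim that, for small $\delta$ and an absolute $a>0$,

$$
O_x\text{ satisfies eq. (16) with }\big(Ch^{-a},\ h(M+e^{h^C})\big).\tag{24}
$$

The reason is that alignment forces every low-energy wave function to vary slowly from sector to sector. A phase jump would allow us to cut the wave function abruptly at almost no energy cost.

To prove eq. (24), put $b=B_h(y)$ and $b'=B_h(y')$ in expression (21). Overlapping pairs contribute at most $Ch^2/\ell^2$ to the average.

Consider first the terms with $\min_\alpha\rho_b^{\alpha\alpha}(\sigma)<3s$. If $\chi(\sigma)\ne0$, some population of $b$ differs from that of $B$ by at least $s/2$, in both $\sigma$ and $\sigma'$. Up to $O(h/\ell)$, $\rho_B$ is the average of $\rho_{b''}$ over $b''=B_h(y'')$, $y''\in B$. These terms therefore contribute at most

$$
C\operatorname{avg}_{y''}\sum_\alpha\omega\big(|\rho_b^{\alpha\alpha}-\rho_{b''}^{\alpha\alpha}|\ge s/4\big).
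$$

By eqs. (15), (18), and (23), each probability is $\preceq(Ch^{-1/5},CM)$, which is sufficient.

For the remaining terms, fix the two exchanged spins $\alpha\ne\beta$. Let $g$ be smooth with $g(y)=1/y$ for $y\ge s$, and define

$$
A=g(\rho_b^{\alpha\alpha})\,g(\rho_b^{\beta\beta})\,\rho_b^{\alpha\beta}\rho_{b'}^{\beta\alpha},\qquad\chi_1=\prod_{\alpha'}\gamma(\rho_b^{\alpha'\alpha'}/s).
$$

The operator $A$ moves each sector one step along a line of sectors. The configurations $\sigma,\sigma'$ lie in consecutive sectors, and $\chi_1=1$ on both. A rank-one projector satisfies $|\Pi^{\alpha\beta}|^2=\Pi^{\alpha\alpha}\Pi^{\beta\beta}$. Thus the symbol of $A$ is $1+O(\delta)$ wherever the symbol of $\chi_1$ is nonzero and $m=m(\xi_b,\xi_{b'})=O(\delta)$. By eq. (15), for $0\le l\le k+1$ and any vector $\Xi$,

$$
\|\chi_1A^l(1-A)^k\Xi\|^2\le\big[(C\delta)^{2k}+C^kh^{-2}\big]\|\Xi\|^2+\frac{C^k}\delta\langle\Xi|V^\dagger(m-C\delta)_+V|\Xi\rangle.\tag{25}
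$$

We combine this with a Remez-type extrapolation. For any $k$-element set $\mathcal J\subset\{1,\dots,2k+1\}$, the Lagrange coefficients $c_j=\prod_{i\in\mathcal J\setminus\{j\}}i/(i-j)$ satisfy

$$
1-\sum_{j\in\mathcal J}c_jz^j=(1-z)^k\sum_{l=0}^{k+1}c'_lz^l.
$$

We have $|c_j|\le(4k+2)^{k-1}/(k-1)!\le C^k$. Expanding $(1-z)^{-k}$ then gives $|c'_l|\le C^k$. Suppose that $\chi_1(\sigma)=1$ and that $\Xi$ vanishes on $k$ of the $2k+1$ sectors preceding that of $\sigma$; empty sectors are allowed. Substituting $A$ for $z$ yields

$$
|\Xi(\sigma)|^2\le C^k\sum_l\big|\big(\chi_1A^l(1-A)^k\Xi\big)(\sigma)\big|^2.\tag{26}
$$

Take the minimizer $\tilde\varphi$ in eq. (13), and put $\Xi_i=F_i(\tilde\varphi)|\Phi|$. Let $Y(\sigma)^2$ be the sum over $i$ of the right side of eq. (26) with $\Xi=\Xi_i$.

Suppose that $\tilde\varphi(\sigma)$ and $\tilde\varphi(\sigma')$ are more than $\epsilon$ apart on the circle. There are functions $F_i,F_{i'}$ with disjoint supports that exceed $1/2$ at these two phases, respectively. On every sector, one of $\Xi_i,\Xi_{i'}$ vanishes. One of them therefore vanishes on at least $k$ of the $2k$ sectors preceding both configurations. Equation (26) gives

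$$
\min\big(|\Phi(\sigma)|,|\Phi(\sigma')|\big)\le2Y(\sigma)+2Y(\sigma').
$$

The pairs with such a jump contribute at most $8\|Y\|$ to expression (21). The other pairs contribute at most $\epsilon+2\sqrt{\Delta_y}$. The total is at most $C\epsilon+C(\Delta_y+\|Y\|^2)/\epsilon$.

Replacing $\Xi_i$ by $F_i(\varphi)|\Phi|$ changes the vectors by at most $C\epsilon^{-2}\Delta_y$ in total squared norm. For small $\delta$, eq. (25) therefore gives

$$
\|Y\|^2\le4^{-k}+C^k\big[h^{-2}+\epsilon^{-2}\Delta_y+\delta^{-1}\langle(m-C\delta)_+\rangle_{\rm mix}\big].
$$

Here "mix" is the normalized mixture of the vectors $F_i(\varphi)|\Phi|$. It is independent of $y,y'$, and its excess energy is bounded by eq. (7). Choose the largest $k$ with $C^k\le h^{1/10}$. Then choose $\epsilon=h^{-a}$, with $a\le1/40$ so small that $4^{-k}\le C\epsilon^2$. Equations (13) and (23) now prove eq. (24).

We are ready for the induction. Put

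$$
\ell_j=2^{k_j},\qquad k_{j+1}=\lceil1.02\,k_j\rceil,\qquad\theta_j=k_j^{-a'}\qquad(j\ge1),
$$

where $a'>0$ is a small absolute constant. We choose $\delta$ first, then a large $k_1$, then $r_*$, and finally $c$. For large $k_1$, we have $\ell_{j+2}\le\ell_j^{1.05}$, and $\sum_j\theta_j$ is as small as we wish compared with $\delta$. Together with eq. (5), we prove

$$
(m_u^{\ell_j}-\theta_j)_+\preceq\big(\ell_j^{-1/5},\ \ell_{j+1}^{3.55}\big)\qquad(|u|\le\ell_{j+1}).\tag{27}
$$

Equation (10) gives eq. (5) for $\ell_1\le r\le r_*$. Combined with eqs. (22) and (20) at $\theta=\theta_j/C$, it also gives eq. (27) whenever $2\ell_{j+1}\le r_*$. We take $r_*$ so large that all remaining $j$ satisfy $\ell_j\ge\exp(\ell_1^C)$, with $C$ as in eq. (24).

Suppose that eq. (5) holds at some $r\in[\ell_{j+1},\ell_{j+2}]$, and that eq. (27) holds at all indices below $j$. Since $r^{3.5}\le\ell_j^{3.7}$, eqs. (22) and (20) give

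$$
(m_u^{\ell_j}-C\delta)_+\preceq(\ell_j^{-1/5},\ Cr^{3.5}/\delta)\qquad(|u|\le r/2).
$$

To compare two blocks of side $\ell_i$, $i\le j$, first pass from each to the block of side $\ell_j$ with the same corner, using eqs. (18) and (27) at every intermediate scale. Then join the two large blocks by at most $3n$ steps of length at most $r/2$. Because $\ell_j^{3.55}\le r^{3.5}$, we obtain, for any integer $n\ge1$,

$$
(m_u^{\ell_i}-Cn\delta)_+\preceq\big(Cn\ell_i^{-1/5},\ Cnr^{3.5}/\delta\big)\qquad(|u|\le nr).\tag{28}
$$

This estimate advances both statements. To obtain eq. (27) at an index $j$ not already covered, take $r=2\ell_{j+1}$ and $n=1$. Let $h=\ell_i$ be the largest scale with $e^{h^C}\le\ell_j$, so that $k_j^{1/C'}\le h\le k_j$ for an absolute $C'$. Equation (28) is then hypothesis (23). For small $a'$, eq. (24) gives eq. (16) with $\theta=\theta_j/C$ and $M\le C_\delta k_j\ell_{j+1}^{3.5}$. Equation (20) now yields eq. (27). Thus eq. (5) on the interval $[\ell_1,r]$ implies eq. (27) for every $j$ with $2\ell_{j+1}\le r$. This includes all the indices needed for eq. (28) at $r$.

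To advance eq. (5), take $i=1$ and $n=R$, where $R$ is a large integer. Let $B=B_{\ell_1}(x)$ and $B'=B_{\ell_1}(x')$, with $|x'-x|\le Rr$. By eq. (4),

$$
D_{xx'}\le C\operatorname{avg}_{y\in B,\,y'\in B'}\big(D_{xy}+D_{yy'}+D_{y'x'}\big).
$$

Up to $C/\ell_1$, the middle average equals the expectation of

$$
1-\operatorname{tr}\xi_B\xi_{B'}=\tfrac12(1-\operatorname{tr}\xi_B^2)+\tfrac12(1-\operatorname{tr}\xi_{B'}^2)+\tfrac12\|\xi_B-\xi_{B'}\|^2.
$$

All terms involving a single block are controlled by eqs. (10) and (15). By eq. (18), the last term is at most $CR^2\delta^2+C(m-CR\delta)_+$. Hence, with an absolute constant $C_1$,

$$
D_{xx'}\preceq\big(C_1R^2\delta^2+C_1R\ell_1^{-0.1},\ C_1Rr^{3.5}/\delta\big).
$$

We specify the initial choice of $\delta$ as $\delta=1/(2C_1R^2)$, with $R\ge4C_1^4$ arbitrarily large. For large $\ell_1$, the first entry is at most $\delta$. The second is $2C_1^2R^3r^{3.5}\le(Rr)^{3.5}$. This is eq. (5) at $Rr$.

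We stop when $r\ge L/2$, so all blocks used fit in the lattice. Since $\mathcal E(\Psi)=0$, we have proved

$$
\langle\Psi|p_xp_yW_{xy}|\Psi\rangle\ge1-\delta\qquad\text{for all }x\ne y\text{ and all }L.\tag{29}
$$

It remains to identify this order. Let $\bar{\mathbf S}$ and $\bar Q^{ab}$ be the lattice averages of $p_x\mathbf S_x$ and of $p_x\big(\frac12\{S_x^a,S_x^b\}-\frac23\delta_{ab}\big)$, respectively. The lattice average $\bar\rho$ of $\rho_x$ satisfies the spin-1 identity

$$
\operatorname{tr}\bar\rho^2=\tfrac13(\operatorname{tr}\bar\rho)^2+\tfrac12\bar{\mathbf S}^2+\sum_{a,b}(\bar Q^{ab})^2.
$$

By eq. (29), the expectation of the left side is at least $1-\delta$. By eq. (9), $\langle d_x\rangle\le Cc^2$. Since $\Psi$ is a singlet [7], the moment of the singly occupied sites is canceled by that of the others, and so $\langle\bar{\mathbf S}^2\rangle\le Cc^2$. Rotation invariance now gives

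$$
\langle(\bar Q^{zz})^2\rangle=\frac2{15}\sum_{a,b}\langle(\bar Q^{ab})^2\rangle\ge\frac4{45}-C(\delta+c^2).
$$

The difference $\hat Q_z-\bar Q^{zz}$ commutes with $\bar Q^{zz}$ and is bounded in modulus by $CN_s^{-1}\sum_xd_x$. This proves (B).

For (C), we use a variational argument of the type introduced in ref. 17. Take $c\le\delta$ and $L$ large. The preceding bounds and eq. (15) show that, with probability at least $1/2$, the lattice average $\bar\xi$ is within $C\delta$ of a rank-one projector with zero spin. Such a projector describes a state with $\mathbf n\cdot\mathbf S=0$ for some axis $\mathbf n$. The distribution of $\bar\xi$ is rotation invariant, so the probability that $\bar\xi^{00}\ge1-C\delta$ is bounded below independently of $L$.

By eq. (15), there is then a fixed smooth function $f$, supported above $1-C'\delta$, for which $\|f(\bar\rho^{00})\Psi\|$ is bounded below. The excess energy of this vector is $\frac12\langle[f,[\mathcal H,f]]\rangle=O(J/N_s)$ by eqs. (9) and (14). Since $N_0\ge N_s\bar\rho^{00}$, comparison with it shows that any unit-filling ground state of $\mathcal H-qN_0$ has

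$$
\langle N_0\rangle/N_s\ge1-C'\delta-O\big(J/(qN_s^2)\big).
$$

This proves (C) and completes the proof of the theorem.

The nematic tensor selected in (C) is close to $(Q_x,Q_y,Q_z)=(1/3,1/3,-2/3)$. The rod-like tensor $(-1/6,-1/6,1/3)$ of ref. 4 is the average of such polar tensors over axes in the $xy$ plane. Taken by itself as the order parameter, it would give only $1/45$ in eq. (2). In the range of the theorem, the order is therefore polar, as Ueltschi argued heuristically for the spin model [18].

Our constants are uniform as $t\to0$. In that limit, at fixed $L$, the ground state is governed by $-\sum_{\langle x,y\rangle}[J_1\mathbf S_x\cdot\mathbf S_y+J_2(\mathbf S_x\cdot\mathbf S_y)^2]$, with $J_2>0$ and $J_1/J_2=1-2U_2/U_0$ [3]. Equation (2) thus also holds for the singlet ground state of this square-lattice model when $1-2c\le J_1/J_2<1$. This interval lies outside the reflection-positive range $J_1/J_2\le1/2$ of ref. 11.

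To summarize, we have proved that the $S=1$ BHM on the square lattice has a Mott phase with nearly saturated polar nematic order at unit filling. Together with the ferromagnetic theorem of ref. 7, this determines the magnetic order deep in the first Mott lobe for small $U_2$ of either sign. The threshold $c$ supplied by the proof is very small, and we have not evaluated it. We make no claim for the ratios $U_2/U_0=0.1$ and $0.3$ simulated in ref. 4, or for the superfluid phase and the transition itself.

---

[1] M. Greiner, O. Mandel, T. Esslinger, T. W. Hänsch, and I. Bloch, Nature **415**, 39 (2002).

[2] E. Demler and F. Zhou, Phys. Rev. Lett. **88**, 163001 (2002).

[3] A. Imambekov, M. Lukin, and E. Demler, Phys. Rev. A **68**, 063602 (2003).

[4] Y. Toga, H. Tsuchiura, M. Yamashita, K. Inaba, and H. Yokoyama, arXiv:1204.1175.

[5] L. de Forges de Parny, F. Hébert, V. G. Rousseau, and G. G. Batrouni, Phys. Rev. B **88**, 104509 (2013).

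[6] L. de Forges de Parny, H. Yang, and F. Mila, Phys. Rev. Lett. **113**, 200402 (2014).

[7] H. Katsura and H. Tasaki, Phys. Rev. Lett. **110**, 130405 (2013).

[8] H. Tasaki, arXiv:1302.6349.

[9] K. Harada and N. Kawashima, Phys. Rev. B **65**, 052403 (2002).

[10] K. Tanaka, A. Tanaka, and T. Idogaki, J. Phys. A **34**, 8767 (2001); B. Lees, arXiv:1406.1044.

[11] D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).

[12] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer, and E. Khalaf, arXiv:2611.03241.

[13] *Néel order at strong coupling in the half-filled Hubbard model*, arXiv:2612.23527.

[14] OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, preprint (2026), github.com/openai/math.

[15] M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej, and J. Yngvason, Phys. Rev. A **70**, 023612 (2004); R. Fernández, J. Fröhlich, and D. Ueltschi, Commun. Math. Phys. **266**, 777 (2006).

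[16] *Rigorous lower bound on the Mott gap in the Hubbard model on arbitrary graphs*, arXiv:2612.19847.

[17] T. A. Kaplan, P. Horsch, and W. von der Linden, J. Phys. Soc. Jpn. **58**, 3894 (1989).

[18] D. Ueltschi, Phys. Rev. E **91**, 042132 (2015).
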